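# ELEMENTARY ABELIAN SUBGROUPS AND THE STRONG REGULARITY CONJECTURE IN GROUP COHOMOLOGY

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $G$ be a finite group and $k$ a field of characteristic $p$. By a theorem of Symonds, the $i$th local cohomology module of $H^*(G,k)$ vanishes above degree $-i$. We compute it in degree $-i$, for all $G$ and all $i$, by counting certain connected components in a poset of elementary abelian $p$-subgroups. This determines the best possible filter-regular type of the Dickson invariants, and gives a group theoretic criterion for the existence of a very strongly quasi-regular sequence.

It follows that the strong form of Benson's regularity conjecture is false at every prime. The smallest counterexamples have order $2^8$ for $p=2$ and $p^7$ for $p$ odd. The conjecture is true in $p$-rank at most four and false in $p$-rank five, and Benson's theorem for Cohen–Macaulay defect at most two does not extend to defect three.

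## 1. INTRODUCTION

This paper concerns the local cohomology of the cohomology ring of a finite group $G$ over a field $k$ of characteristic $p$. Write $r$ for the $p$-rank of $G$. Benson [2] conjectured that $H^*(G,k)$ has Castelnuovo–Mumford regularity zero, and Symonds [15] proved this. Thus
$$H^{i,j}_{\mathfrak m}H^*(G,k)=0\qquad\text{for } i+j>0 .$$
When the Krull dimension exceeds the depth by at most two, Theorem 1.5 of [2] gives more, namely a very strongly quasi-regular sequence. Benson suggested in §3 of that paper that such a sequence always exists. This has become known as the strong regularity conjecture [7, 8, 11].

**Conjecture 1.1** (Benson). The ring $H^*(G,k)$ has a very strongly quasi-regular sequence. Equivalently, $H^{i,-i}_{\mathfrak m}H^*(G,k)=0$ for all $i<r$.

Green [7] and Green and King [8] verified the conjecture for groups of order less than $256$, with the help of a computer. Kuhn [12, §2] proved the required vanishing when $i<r$ is the rank of the largest central elementary abelian $p$-subgroup. Cameron [3, §1] lists the conjecture as open, and records that by Symonds' work it can only fail when $i$ is the rank of a maximal elementary abelian $p$-subgroup.

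We settle the conjecture by computing the groups in question. Fix $i\ge 0$. On the set of elementary abelian $p$-subgroups of $G$ of rank at least $i-1$, consider the equivalence relation generated by inclusion and conjugacy. We call its equivalence classes the *$i$-classes*. An $i$-class is *closed* if the largest rank of a member is exactly $i$. Let $b_i(G)$ be the number of closed $i$-classes. Then $b_r(G)\geq 1$, so we may define
$$s(G)=\min\{i\mid b_i(G)\neq 0\}\le r .$$

Our main theorem is the following. It is a special case of Theorem 5.1, which also covers compact Lie groups.

**Theorem 1.2.** *For every finite group $G$ and every $i\geq 0$,*
$$\dim_k H^{i,-i}_{\mathfrak m}H^*(G,k)=b_i(G).$$

In §6 we deduce the following extension of Theorem 1.5 of [2] to all finite groups. The terminology is recalled in §2.

**Theorem 1.3.** *Suppose that $p$ divides $|G|$, and set $s=s(G)$.*

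(i) *Every filter-regular system of parameters in $H^*(G,k)$, and in particular the sequence of Dickson invariants, has type*
$$(-1,-2,\dots,-s,\,-s,\,-s-1,\dots,-r).$$
*Any admissible type for such a system is termwise at least as large as this one.*

(ii) *There is a very strongly quasi-regular sequence in $H^*(G,k)$ if and only if $s=r$.*

(iii) *If $s<r$, then the depth of $H^*(G,k)$ is at most $s-2$.*

So Conjecture 1.1 is a statement about elementary abelian subgroups. The next two theorems, proved in §7 and §8, locate the point at which it stops being true. By the *defect* of $G$ we mean the Krull dimension of $H^*(G,k)$ minus its depth.

**Theorem 1.4.** *Conjecture 1.1 holds for $G$ in each of the following cases.*

(i) *The defect of $G$ is at most two.*

(ii) *The $p$-rank of $G$ is at most four.*

(iii) *A Sylow $p$-subgroup of $G$ has order at most $p^6$, or $p=2$ and it has order at most $2^7$.*

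Part (i) is Benson's theorem, and part (iii) for $p=2$ is essentially the theorem of Green and King. Our proofs of these are new and need no computer.

**Theorem 1.5.** *Each of the three bounds in Theorem 1.4 is best possible, for every prime $p$. More precisely, there are $p$-groups with the following invariants, and Conjecture 1.1 fails for all of them.*

| prime | order | $r$ | $s$ | depth |
|---|---|---|---|---|
| $p$ odd | $p^7$ | $5$ | $4$ | $2$ |
| $p=2$ | $2^9$ | $5$ | $4$ | $2$ |
| $p=2$ | $2^8$ | $6$ | $5$ | $3$ |

*It also fails for the simple groups $PSL(n,p^m)$ whenever $n\ge 4$ and $m\ge 2$.*

The framework for the proof of Theorem 1.2 is that of Symonds [15]. Quillen's method [13] replaces $G$ by an elementary abelian group acting on a manifold, and Duflot's filtration [5] breaks the equivariant cohomology into Cohen–Macaulay layers. Cameron [3] assembled the local cohomology of the layers into a complex, and Allday, Franz and Puppe [1] study the closely related Atiyah–Bredon complex. The new step is to apply Greenlees' spectral sequence [9] to two adjacent layers at a time. It then collapses, and the group we want can be found by counting connected components.

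## 2. NOTATION AND CONVENTIONS

All cohomology has coefficients in $k$. For a graded module $M$, we write $H^{j,t}_{\mathfrak m}M$ for the degree $t$ part of the $j$th local cohomology with respect to the ideal $\mathfrak m$ of positive degree elements. We write $a^j_{\mathfrak m}(M)$ for the largest $t$ such that this is nonzero, or $-\infty$ if there is none. Local cohomology is computed by the stable Koszul complex on a system of parameters. It is therefore unchanged when scalars are restricted along a module-finite map of rings. The depth of a nonzero finitely generated module $M$ is the least $j$ with $H^j_{\mathfrak m}M\neq0$.

We say that a sequence of integers $(d_0,\dots,d_r)$ is *admissible* if it satisfies Condition 3.1 of [2], that is,
$$d_0\geq -1,\qquad d_{i-1}-1\le d_i\le d_{i-1}\quad(1\le i\le r).$$
Let $\zeta_1,\dots,\zeta_r$ be a homogeneous system of parameters in $H^*(G,k)$, of degrees $n_1,\dots,n_r$, and put $\zeta_{r+1}=0$. The system is *filter-regular of type* $(d_0,\dots,d_r)$ if, for $0\le i\le r$, the kernel of $\zeta_{i+1}$ on $H^*(G,k)/(\zeta_1,\dots,\zeta_i)$ vanishes in degrees greater than $n_1+\dots+n_i+d_i$. It is *very strongly quasi-regular* if it has type $(-1,-2,\dots,-r,-r)$.

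**Theorem 2.1** (Benson [2, Theorem 4.5 and Corollary 9.8])**.** *The Dickson invariants form a filter-regular system of parameters in $H^*(G,k)$. If $(d_0,\dots,d_r)$ is admissible, then a filter-regular system of parameters has this type if and only if $a^i_{\mathfrak m}H^*(G,k)\le d_i$ for $0\le i\le r$.* □

We shall also use Duflot's theorem [4] that the depth of $H^*(G,k)$ is at least the $p$-rank of the center of $G$.

In §§3–5, $S$ denotes an elementary abelian $p$-group of rank $n$. We write $t_1,\dots,t_n\in H^2(S,k)$ for the periodicity classes of its $n$ cyclic factors. They form a system of parameters. If $W$ is a $kS$-module, then $W_S=k\otimes_{kS}W$ denotes the coinvariants. Borel equivariant cohomology is written $H^*_S$.

## 3. THE LOCAL COHOMOLOGY SPECTRAL SEQUENCE

In this section we give the form of Greenlees' spectral sequence [9] that we need. We include a proof because the coefficients are a complex rather than a module.

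**Proposition 3.1.** *Let $C$ be a cochain complex of $kS$-modules, zero in negative degrees, with $H^q(C)=0$ for $q>N$. There is a spectral sequence, natural in $C$, with*
$$E_2^{j,t}=H^{j,t}_{\mathfrak m}H^*(S,C),\qquad d_\ell\colon E_\ell^{j,t}\to E_\ell^{j+\ell,\,t-\ell+1}.$$
*Its abutment is zero in total degrees greater than $N$, and is $H^N(C)_S$ in total degree $N$. The abutment has a natural finite decreasing filtration whose $j$th quotient is $E_\infty^{j,*}$.*

*Proof.* For a group $\Gamma=\langle g\rangle$ of order $p$, let $D$ be the complex
$$k\Gamma\xrightarrow{\,g-1\,}k\Gamma\xrightarrow{(g-1)^{p-1}}k\Gamma\xrightarrow{\,g-1\,}\cdots$$
in degrees $0,1,2,\dots$. This is the $k\Gamma$-dual of the periodic resolution of $k$. Let $t$ be the chain map raising degrees by two. Then $D[t^{-1}]$ is the doubly infinite periodic complex, and $D[t^{-1}]/D$ is a free resolution of $k$ ending in degree $-1$.

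Form the total complex of $D\to D[t^{-1}]$, with the two terms in Koszul degrees zero and one. It maps onto a free resolution of $k$ ending in degree zero. This map is split in each degree, and its kernel is the contractible total complex of the identity map $D\to D$. So it is a homotopy equivalence over $k\Gamma$.

Now let $D_S$ be the tensor product of the complexes $D$ for the $n$ cyclic factors of $S$. The cohomology of $D_S\otimes_{kS}C$ is $H^*(S,C)$, with its usual action of $R=k[t_1,\dots,t_n]$. Let $\mathcal K$ be the stable Koszul complex of $R$ on $t_1,\dots,t_n$. Taking the tensor product of the $n$ equivalences above shows that $\mathcal K\otimes_RD_S$ is homotopy equivalent to a free resolution $P_*$ of $k$ over $kS$, placed in degrees at most zero. Hence
$$\mathcal K\otimes_RD_S\otimes_{kS}C\;\simeq\;P_*\otimes_{kS}C .$$
Filter the left hand side by Koszul degree. This filtration is finite, and since localization is exact it gives the stated $E_2$ page.

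To compute the right hand side, we may replace $C$ by its truncation at degree $N$. The cohomology then vanishes above degree $N$, and in degree $N$ it is $H^N(C)_S$ by right exactness of the tensor product. □

If $C$ is the singular cochain complex of a pair of $S$-spaces, then $H^*(S,C)$ is the equivariant cohomology of the pair.

## 4. THE DUFLOT FILTRATION

Throughout this section, $X$ is a closed connected smooth manifold of dimension $N$, oriented over $k$, on which $S$ acts smoothly and preserves the orientation. For each integer $j$, let $X_j$ be the closed set of points whose stabilizer has rank at least $j$, and let $V_j=X\setminus X_{j+1}$. By [10], $X$ has an equivariant triangulation in which the fixed point sets of all subgroups, and hence the $X_j$, are subcomplexes. For $u\le v$, set
$$Q(u,v)=H^*_S(V_v,V_{u-1}),\qquad Q(j)=Q(j,j).$$
Thus $Q(u,v)=H^*_S(X)$ when $u\le0$ and $v\ge n$.

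The first lemma is due to Duflot [5]; see also [3, 15].

**Lemma 4.1.** (i) *For $u\le v<w$, there is a short exact sequence*
$$0\to Q(v+1,w)\to Q(u,w)\to Q(u,v)\to0. \tag{4.2}$$

(ii) *$H^\ell_{\mathfrak m}Q(j)=0$ for $\ell\neq j$.*

*Proof.* The set $V_j\setminus V_{j-1}$ is a finite disjoint union of invariant submanifolds $Y$, closed in $V_j$. Each $Y$ is the $S$-orbit of a component of the set of points with a given stabilizer $A$ of rank $j$. Write $S=A\times B$. Then $B$ acts freely on $Y$, the manifold $Y/B$ is connected, and
$$H^*_S(Y)\cong H^*(A,k)\otimes H^*(Y/B).$$
The group $A$ acts on the fibers of the normal bundle of $Y$ without nonzero fixed vectors. For $p$ odd, the decomposition into isotypic components therefore gives this bundle an $S$-invariant complex structure. So for every $p$ there is a Thom isomorphism
$$Q(j)\cong\bigoplus_Y H_S^{*-\operatorname{codim}Y}(Y).$$
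The positive degree elements of $H^*(B,k)$ act nilpotently on $H^*_S(Y)$, and $H^*_S(Y)$ is free over the polynomial ring on the $j$ periodicity classes of $A$. This proves (ii).

The composite $Q(j)\to H^*_S(V_j)\to\bigoplus_YH^*_S(Y)$ is multiplication by the Euler class on each summand. The component of this class in $H^*(A,k)\otimes H^0(Y/B)$ is a product of Euler classes of nontrivial irreducible representations of $A$, and so it is not a zero divisor. Filtering by degree in $H^*(Y/B)$, we see that the Euler class is not a zero divisor either.

Hence $Q(j)\to H^*_S(V_j)$ is injective, and $H^*_S(V_j)\to H^*_S(V_{j-1})$ is surjective, for every $j$. So $Q(u,v)$ is the kernel of the surjection $H^*_S(V_v)\to H^*_S(V_{u-1})$, and (i) follows. □

For $u\le v$, let $h(u,v)$ be the number of connected components of $X_u/S$ which do not meet $X_{v+1}/S$.

**Lemma 4.3.** *The spectral sequence of Proposition 3.1 for the pair $(V_v,V_{u-1})$ has $E_2$ page $H^{*,*}_{\mathfrak m}Q(u,v)$. Its abutment is zero in total degrees greater than $N$. In total degree $N$ it is $H_0(X_u,X_{v+1})_S$, which has dimension $h(u,v)$.*

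*Proof.* Alexander–Lefschetz duality [14, Theorem 6.2.17], dualized over $k$, gives isomorphisms
$$H^q(X\setminus X_{v+1},X\setminus X_u)\cong H_{N-q}(X_u,X_{v+1}).$$
They are natural for inclusions, and they commute with $S$ because $S$ preserves the orientation. The right hand side is zero for $q>N$. For $q=N$ it is the permutation module on the components of $X_u$ which do not meet $X_{v+1}$, and its coinvariants have a basis indexed by the orbits. □

The following is the main theorem of this section. Part (i) is due to Symonds [15].

**Theorem 4.4.** (i) *$H^{j,t}_{\mathfrak m}H^*_S(X)=0$ for $j+t>N$.*

(ii) *For $i\geq 0$, the dimension of $H^{i,N-i}_{\mathfrak m}H^*_S(X)$ is the number of components of $X_{i-1}/S$ which meet $X_i/S$ but not $X_{i+1}/S$.*

(iii) *If this number is nonzero and $X_{i+1}\neq\varnothing$, then $H^*_S(X)$ has depth at most $i-2$.*

*Proof.* By Lemma 4.1(ii), the spectral sequence for $Q(j)$ is concentrated in column $j$. So Lemma 4.3 gives
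$$H^{j,t}_{\mathfrak m}Q(j)=0\quad(t>N-j),\qquad \dim H^{j,N-j}_{\mathfrak m}Q(j)=h(j,j). \tag{4.5}$$
By (4.2), $Q(u,v)$ has a filtration with quotients $Q(u),\dots,Q(v)$. It follows that
$$H^{j,t}_{\mathfrak m}Q(u,v)=0\quad\text{unless } u\le j\le v\text{ and } j+t\le N. \tag{4.6}$$
This proves (i).

For (ii), we first reduce to two layers. Choose $u\le\min\{0,i-2\}$ and $w>\max\{i,n\}$, so that $Q(u,w)=H^*_S(X)$, and consider the sequences
$$0\to Q(i+1,w)\to Q(u,w)\to Q(u,i)\to0,$$
$$0\to Q(i-1,i)\to Q(u,i)\to Q(u,i-2)\to0 .$$
By (4.6), the local cohomology of $Q(i+1,w)$ vanishes in bidegrees $(i,N-i)$ and $(i+1,N-i)$. That of $Q(u,i-2)$ vanishes in columns $i-1$ and $i$. The long exact sequences therefore give
$$H^{i,N-i}_{\mathfrak m}H^*_S(X)\cong H^{i,N-i}_{\mathfrak m}Q(i-1,i). \tag{4.7}$$

The spectral sequence for $Q(i-1,i)$ lives in two adjacent columns, so $E_2=E_\infty$. Reading off total degree $N$, we obtain
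$$\dim H^{i,N-i}_{\mathfrak m}Q(i-1,i)+\dim H^{i-1,N-i+1}_{\mathfrak m}Q(i-1,i)=h(i-1,i). \tag{4.8}$$
To find the second term, we use the sequence $0\to Q(i)\to Q(i-1,i)\to Q(i-1)\to0$. It gives an exact sequence
$$0\to H^{i-1,N-i+1}_{\mathfrak m}Q(i-1,i)\to H^{i-1,N-i+1}_{\mathfrak m}Q(i-1)\to H^{i,N-i+1}_{\mathfrak m}Q(i).$$
By (4.5), the last term is zero and the middle term has dimension $h(i-1,i-1)$. Combining this with (4.7) and (4.8) gives
$$\dim H^{i,N-i}_{\mathfrak m}H^*_S(X)=h(i-1,i)-h(i-1,i-1).$$
The right hand side counts the components of $X_{i-1}/S$ which miss $X_{i+1}/S$ but do not miss $X_i/S$. This proves (ii).

For (iii), we extend an argument of Kuhn [12, §2]. Let $\rho>i$ be the largest rank of a stabilizer, so that $V_\rho=X$. Consider the map from the spectral sequence of $(X,V_{\rho-1})$ to that of $X$. The source is concentrated in column $\rho$. On abutments in total degree $N$, the map is $H_0(X_\rho)_S\to H_0(X)_S$, which is surjective because $X$ is connected.

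So in total degree $N$, the whole abutment for $X$ lies in filtration $\rho$, and hence $E_\infty^{i,N-i}=0$. By (i), all differentials leaving $E_\ell^{i,N-i}$ are zero. Since $E_2^{i,N-i}\neq0$, some differential $d_\ell$ with $\ell\geq2$ must arrive there. Thus $H^{i-\ell}_{\mathfrak m}H^*_S(X)\neq0$. □

## 5. COUNTING COMPONENTS

In this section we prove Theorem 1.2. Here $G$ may be any compact Lie group, since this costs nothing extra. The definitions of $r$ and $b_i(G)$ are unchanged.

**Theorem 5.1.** *Let $G$ be a compact Lie group of dimension $d$. If $p$ is odd, assume that the adjoint representation preserves orientation. Then for all $i\ge0$,*
$$\dim_kH^{i,-i-d}_{\mathfrak m}H^*(BG)=b_i(G).$$
*If $b_i(G)\neq0$ for some $i<r$, then $H^*(BG)$ has depth at most $i-2$.*

Embed $G$ in a unitary group $U=U(n)$, and let $S\le U$ be the group of diagonal matrices of order dividing $p$. Set
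$$X=G\backslash U,\qquad F=U/S .$$
Then $X$ is a closed connected $S$-manifold of dimension $N=n^2-d$. Its tangent bundle is associated to the representation $\mathfrak u/\mathfrak g$ of $G$, so it is orientable over $k$ by the hypothesis. The group $S$ preserves the orientation, because its action extends to the connected group $U$.

The stabilizer in $S$ of $Gu\in X$ is $S\cap u^{-1}Gu$. The stabilizer in $G$ of $uS\in F$ is the isomorphic group $G\cap uSu^{-1}$. So if $F_j$ denotes the set of points of $F$ whose stabilizer has rank at least $j$, then
$$X_j/S=G\backslash F_j. \tag{5.2}$$

The fixed point sets $F^E$ are usually disconnected. The next lemma shows that this does not affect our count.

**Lemma 5.3.** *Let $E$ be an elementary abelian $p$-subgroup of $G$.*

(i) *$F^E$ is nonempty, and if $B\le E$ then every component of $F^B$ meets $F^E$.*

(ii) *If $E$ has rank at least $i$, then $F^E$ lies in a single component of $F_{i-1}$.*

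*Proof.* The point $uS$ is fixed by $E$ if and only if every column of $u$ is a common eigenvector for $E$. In this case $E$ acts on the columns by a sequence of characters $(\chi_1,\dots,\chi_n)$, which we call the *$E$-pattern* of the point. The patterns which occur are the orderings of the characters of $E$ on $\mathbb C^n$, taken with multiplicity. The points with a given pattern form one orbit of the centralizer $C_U(E)$. This centralizer is a product of unitary groups, so these points form a connected set.

For (i), suppose we are given a $B$-pattern. In each eigenspace of $B$, choose an orthonormal basis of eigenvectors for $E$, and order all these vectors according to the pattern. This gives a point of $F^E$ with the given $B$-pattern.

For (ii), it suffices to join $uS\in F^E$ to the point $u'S$ obtained by interchanging two columns of $u$, say those with characters $\chi$ and $\chi'$. The kernel $B$ of $\chi^{-1}\chi'$ has rank at least $i-1$, and the two points have the same $B$-pattern. So they lie in a connected subset of $F^B\subseteq F_{i-1}$. □

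**Lemma 5.4.** *The number of components of $G\backslash F_{i-1}$ which meet $G\backslash F_i$ but not $G\backslash F_{i+1}$ is $b_i(G)$.*

*Proof.* For $x\in F_{i-1}$, let $\phi(x)$ be the $i$-class of the stabilizer $G_x$. The function $\phi$ is $G$-invariant. It is also locally constant, since by the slice theorem the stabilizers of points near $x$ are conjugate to subgroups of $G_x$. For an $i$-class $\mathcal C$, we have
$$\phi^{-1}(\mathcal C)=\bigcup_{B\in\mathcal C}F^B .$$
For $j\ge i$, this set meets $F_j$ if and only if $\mathcal C$ has a member of rank at least $j$. So it is enough to prove that $G\backslash\phi^{-1}(\mathcal C)$ is connected whenever $\mathcal C$ has a member of rank at least $i$.

Let $\mathcal C$ be such a class. Every $B\in\mathcal C$ is contained in an elementary abelian subgroup $E$ of rank at least $i$. For otherwise $B$ would be maximal of rank $i-1$, and $\mathcal C$ would consist of the conjugates of $B$. By the two parts of Lemma 5.3, $F^B$ lies in a single component of $F_{i-1}$. So $B$ determines a component of $G\backslash F_{i-1}$.

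Conjugate subgroups determine the same component. So do members $B\le B'$ of $\mathcal C$, because $\varnothing\ne F^{B'}\subseteq F^B$. Hence all members of $\mathcal C$ determine the same component, as required. □

*Proof of Theorem 5.1.* We use the following facts from Quillen [13, §6]; see also [15]. There are ring isomorphisms
$$H^*_S(X)\cong H^*_{G\times S}(U)\cong H^*_G(F),$$
and this ring is a finitely generated module over both $H^*(S,k)$ and $H^*(BG)$. The bundle $EG\times_GF\to BG$ is pulled back from $BS\to BU$, and $H^*(BS)\to H^*(F)$ is surjective. So by the Leray–Hirsch theorem, $H^*_G(F)\cong H^*(BG)\otimes H^*(F)$ as $H^*(BG)$-modules. Therefore
$$H^{j,t}_{\mathfrak m}H^*_S(X)\cong\bigoplus_{q}H^{j,t-q}_{\mathfrak m}H^*(BG)\otimes H^q(F). \tag{5.5}$$
In particular, the two rings have the same depth.

Now $F$ is a closed connected orientable manifold of dimension $n^2$, so its top cohomology is $H^{n^2}(F)=k$. Applying Theorem 4.4(i) to the summand $q=n^2$, we recover Symonds' bound
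$$H^{j,t}_{\mathfrak m}H^*(BG)=0\qquad\text{for } j+t>-d .$$
Consequently, for $(j,t)=(i,N-i)$ the summands of (5.5) with $q<n^2$ vanish, and
$$H^{i,N-i}_{\mathfrak m}H^*_S(X)\cong H^{i,-i-d}_{\mathfrak m}H^*(BG).$$
The dimension formula now follows from Theorem 4.4(ii), equation (5.2) and Lemma 5.4.

If $i<r$, then $X_{i+1}$ is nonempty by Lemma 5.3(i) and (5.2). So the statement about depth follows from Theorem 4.4(iii). □

## 6. FILTER-REGULAR SEQUENCES

From now on $G$ is finite. In this section we translate Theorem 1.2 into statements about systems of parameters.

*Proof of Theorem 1.3.* Since $p$ divides $|G|$, we have $b_0(G)=0$, and so $s\geq1$. Write $a^i$ for $a^i_{\mathfrak m}H^*(G,k)$. By Symonds' bound and Theorem 1.2,
$$a^i\le-i-1\quad(i<s),\qquad a^s=-s,\qquad a^i\le-i\quad(i>s).$$
The sequence displayed in (i) is admissible, with $i$th term $-i-1$ for $i<s$ and $-i$ for $i\geq s$. By Theorem 2.1, it is a type for every filter-regular system of parameters.

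Conversely, let $(d_0,\dots,d_r)$ be an admissible type for such a system. Admissibility gives $d_i\geq-i-1$ for all $i$. Theorem 2.1 gives $d_s\geq-s$, and admissibility then gives $d_i\geq-i$ for $i\geq s$. This proves (i).

Part (ii) follows from (i), and part (iii) is contained in Theorem 5.1. □

The numbers $b_i(G)$ can also be read off from a minimal free resolution, as in §5 of [2].

**Corollary 6.1.** *Let $\zeta_1,\dots,\zeta_r$ be a homogeneous system of parameters in $H^*(G,k)$ with degrees $n_j\geq2$. Set $R=k[\zeta_1,\dots,\zeta_r]$ and $\nu=\sum_jn_j$. Then for $0\le i\le r$, the degree $\nu-i$ part of $\operatorname{Tor}^R_{r-i}(H^*(G,k),k)$ has dimension $b_i(G)$. In particular,*
$$\dim_k\bigl(H^*(G,k)/(\zeta_1,\dots,\zeta_r)\bigr)^{\nu-r}=b_r(G).$$

*Proof.* Write $H=H^*(G,k)$. By self-duality of the Koszul complex, the space in question is the degree $-i$ part of $\operatorname{Ext}^i_R(k,H)$. Consider the composite functor spectral sequence
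$$\operatorname{Ext}^u_R(k,H^v_{\mathfrak m}H)\Rightarrow\operatorname{Ext}^{u+v}_R(k,H).$$
Computing the left hand side with the Koszul complex, and using $n_j\geq2$, we see that it vanishes in degrees greater than $-v-2u$. So in degree $-i$ there is nothing with $u+v>i$, and the only term with $u+v=i$ is $(u,v)=(0,i)$. This term is $H^{i,-i}_{\mathfrak m}H$, since elements of degree $-i$ in $H^i_{\mathfrak m}H$ are killed by $\mathfrak m$. Now apply Theorem 1.2. □

## 7. GROUPS SATISFYING THE CONJECTURE

In this section we prove Theorem 1.4.

**Proposition 7.1.** *Suppose that $s(G)<r$, and let $P$ be a Sylow $p$-subgroup of $G$. Then $s(G)\geq4$, $r\geq5$ and $|P|\geq p^{r+2}$. If $p=2$, then $|P|\geq2^8$.*

*Proof.* Set $i=s(G)$, and choose $E\le P$ of rank $i$ in a closed $i$-class of $G$. Choose an elementary abelian subgroup $A\le P$ of rank $r$. Then $E$ and $A$ lie in different $i$-classes.

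Suppose that $i\le2$, and let $Z$ be a central subgroup of $P$ of order $p$. The inclusions $E\le EZ\geq Z\le AZ\geq A$ put $E$ and $A$ in the same $i$-class, a contradiction.

Suppose that $i=3$. Then $r\geq4$, so $P$ is not cyclic, dihedral, semidihedral or generalized quaternion. Hence $P$ has a normal elementary abelian subgroup $W$ of rank two [6, Theorem 5.4.10]. The centralizer $C_P(W)$ has index at most $p$, so $C_E(W)$ has rank at least two. The inclusions
$$E\geq C_E(W)\le C_E(W)W\geq W$$
show that $E$ and $W$ lie in the same $3$-class. The same argument applies to $A$, and we have a contradiction. Thus $i\geq4$ and $r\geq5$.

Since $E$ and $A$ lie in different $i$-classes, $E\cap A$ has rank at most $i-2$. Hence
$$|P|\geq|E|\,|A|/|E\cap A|\geq p^{r+2}.$$

Finally, suppose that $p=2$ and $|P|=2^7$. Then $r=5$, $i=4$, $|E\cap A|=4$ and $P=EA$. The normalizer of $A$ in $P$ is larger than $A$, so it contains an element $e\in E\setminus A$. An involution acting on $\mathbb F_2^5$ fixes a subspace of dimension at least three, so $C_A(e)$ has rank at least three. The elementary abelian group $\langle e\rangle\times C_A(e)$ contains both $C_A(e)\le A$ and the rank three subgroup $\langle e\rangle\times(E\cap A)$ of $E$. So $E$ and $A$ lie in the same $4$-class, a contradiction. □

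*Proof of Theorem 1.4.* If the conjecture fails for $G$, then $s(G)<r$ by Theorem 1.2. Theorem 1.3(iii) shows that the depth is at most $r-3$, which excludes case (i). Proposition 7.1 excludes cases (ii) and (iii). □

The criterion is also easy to apply to some groups of large rank.

**Proposition 7.2.** *Conjecture 1.1 holds for the symmetric groups, at every prime.*

*Proof.* Take a closed $i$-class in $\Sigma_n$, and choose a member $E$ of rank $i$ with as many orbits as possible. Since $E$ is a maximal elementary abelian subgroup, it is the direct product of the regular permutation groups which it induces on its orbits.

Suppose that one of these factors has rank $m\geq2$, and let $W$ be a subgroup of index $p$ in it. Replace that factor by the product of the groups induced by $W$ on its $p$ orbits. This product contains $W$ and has rank $p(m-1)\geq m$. So the resulting group lies in the same $i$-class as $E$ and has rank at least $i$, hence exactly $i$. It has more orbits than $E$, a contradiction.

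Thus $E$ is generated by disjoint $p$-cycles, and $i=\lfloor n/p\rfloor$ by maximality. So only one value of $i$ has $b_i\neq0$, and this value must be $r$. □

## 8. COUNTEREXAMPLES

In this section we prove Theorem 1.5. Each example is recognized by the following lemma.

**Lemma 8.1.** *Let $E\le G$ be an elementary abelian $p$-subgroup of rank $i\geq1$. Suppose that, for each subgroup $B$ of index $p$ in $E$, every element of order $p$ in $C_G(B)$ lies in $E$. Then $H^{i,-i}_{\mathfrak m}H^*(G,k)\neq0$.*

*Proof.* Any elementary abelian subgroup containing such a $B$ lies in $E$. So the $i$-class of $E$ consists of the conjugates of $E$ and of its subgroups of index $p$. This class is closed, and Theorem 1.2 applies. □

**Example 8.2** (order $256$). Let $p=2$, and let $V$ be an additive subgroup of order four in $\mathbb F_8$. Let $G$ be the group of matrices
$$\begin{pmatrix}1&a&c\\0&1&b\\0&0&1\end{pmatrix},\qquad a\in V,\quad b,c\in\mathbb F_8 .$$
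Such a matrix squares to the identity if and only if $ab=0$. So the maximal elementary abelian subgroups are $E=\{b=0\}$, of rank five, and $A=\{a=0\}$, of rank six. In particular, $r=6$.

Every subgroup of index two in $E$ contains an element with $a\neq0$, and the centralizer of such an element is $E$. By Lemma 8.1,
$$H^{5,-5}_{\mathfrak m}H^*(G,k)\neq0 .$$
The center has rank three, so Duflot's theorem and Theorem 1.3(iii) give $3\le\operatorname{depth}\le s-2\le3$. Hence the depth is three and $s=5$.

**Example 8.3** (rank five). Let $\mathbb F$ be the field with $p^2$ elements. We define an abelian group $Z$, maps $\iota,\theta\colon\mathbb F\to Z$ and a sign $\varepsilon$ as follows.

- If $p$ is odd, put $Z=\mathbb F$, $\iota(a)=a$, $\theta(a)=a^2/2$ and $\varepsilon=1$.
- If $p=2$, put $Z=(\mathbb Z/4)[\omega]/(\omega^2+\omega+1)$, so that $Z/2Z=\mathbb F$. Put $\iota(a)=2\tilde a$, $\theta(a)=\tilde a^2$ and $\varepsilon=-1$, where $\tilde a\in Z$ is a lift of $a$. Neither map depends on the choice of lift.

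In both cases, $\iota$ is an additive isomorphism onto the subgroup of $Z$ killed by $p$, and
$$\varepsilon\iota=\iota,\qquad\theta(a+a')=\theta(a)+\theta(a')+\iota(aa'). \tag{8.4}$$
Make $M=\mathbb F\times\mathbb F\times Z$ into a group by setting
$$(a,b,z)(a',b',z')=(a+a',\,b+b',\,z+z'+\iota(ab')).$$
Two elements commute if and only if $ab'=a'b$. Define
$$x(a,b,z)=(a,\,a+b,\,\varepsilon z+\theta(a)).$$
By (8.4), $x$ is an automorphism of $M$. It has order $p$: for $p$ odd we have $x^j(a,b,z)=(a,ja+b,z+j\theta(a))$, while for $p=2$ we have $x^2(a,b,z)=(a,b,z)$. Let $G=M\rtimes\langle x\rangle$. This group has order $p^7$ if $p$ is odd, and order $2^9$ if $p=2$.

The image in $\mathbb F^2$ of an abelian subgroup of $M$ lies in a one dimensional $\mathbb F$-subspace. So $M$ has $p$-rank at most four, and $r\le5$. On the other hand, $x$ centralizes the rank four subgroup $\{(0,b,\iota(c))\}$. Thus $r=5$.

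Let $E=\{(a,0,\iota(c))\}$, which is elementary abelian of rank four. Every subgroup of index $p$ in $E$ contains an element $e=(a,0,\iota(c))$ with $a\neq0$. The group $M$ acts trivially on $M/Z=\mathbb F^2$, while $x^j$ sends $(a,0)$ to $(a,ja)$. So $C_G(e)$ is contained in $M$, and hence
$$C_G(e)=\{(a',0,z')\}\cong\mathbb F\times Z .$$
Every element of order $p$ in this group lies in $E$. By Lemma 8.1,
$$H^{4,-4}_{\mathfrak m}H^*(G,k)\neq0 .$$
The rank two subgroup $\{(0,0,\iota(c))\}$ is central, so $2\le\operatorname{depth}\le s-2\le2$. Hence the depth is two and $s=4$.

**Example 8.5** (simple groups). Let $G=SL(n,q)$ with $q=p^m$, $m\geq2$ and $n\geq4$. Fix a nonzero vector $v\in\mathbb F_q^n$. Let $E$ be the group of maps $w\mapsto w+f(w)v$, where $f$ runs over the linear forms vanishing on $v$. Then $E$ is elementary abelian of rank $m(n-1)$.

Let $B$ have index $p$ in $E$. Since $m\geq2$, the forms occurring in $B$ lie in no $\mathbb F_q$-hyperplane of the space of forms vanishing on $v$, so they span it. Hence $C_G(B)=C_G(E)$. An element of this centralizer acts by the same scalar on $v$ and on $\mathbb F_q^n/\langle v\rangle$. If it has order $p$, then the scalar is one and the element lies in $E$. So Lemma 8.1 applies with $i=m(n-1)$.

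The block unitriangular matrices with diagonal blocks of sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$ form an elementary abelian subgroup of rank $m\lfloor n^2/4\rfloor$. Therefore
$$s\le m(n-1)<m\lfloor n^2/4\rfloor\le r .$$
The center of $G$ has order prime to $p$, so $PSL(n,q)$ has the same cohomology ring as $G$.

These three examples complete the proof of Theorem 1.5. □

**Remarks 8.6.** (i) Example 8.5 shows that $s/r$ can be arbitrarily small. So no weakening of Conjecture 1.1 can hold which only excludes a bounded number of values of $i$ just below $r$.

(ii) A Sylow $2$-subgroup of $PSL(3,4)$ has exactly two maximal elementary abelian subgroups. They are normal, have rank four, and meet in a subgroup of rank two. So $b_4=2$. This explains the two dimensional space $H^{4,-4}_{\mathfrak m}$ found by computation and reported in Remarks 10.6(vi) of [2].

(iii) Theorem 1.2 decides exactly when $a^i_{\mathfrak m}H^*(G,k)=-i$. When $b_i(G)=0$, it gives $a^i_{\mathfrak m}H^*(G,k)\le-i-1$ but does not determine the value.
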